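\documentclass[11pt,reqno]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb,amsthm,mathtools,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[Einstein limits need not be real analytic]{Non-collapsed Einstein limit spaces\\ need not be real analytic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension $n\geq5$ a non-collapsed Gromov--Hausdorff limit of closed Ricci-flat manifolds need not be locally homeomorphic to a real analytic set. This answers a folklore question and disproves a conjecture of Naber. The same failure occurs for simply connected manifolds with holonomy $G_2$. We also find a limit of polarized Calabi--Yau threefolds which is not locally bi-Lipschitz, or even quasisymmetric, to any subanalytic set.
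\end{abstract}

\maketitle

\section{Introduction}

A \emph{non-collapsed Einstein limit space} is a pointed Gromov--Hausdorff limit of complete Einstein $n$-manifolds whose Einstein constants are bounded and whose unit balls at the base points have volume bounded from below. Outside a closed set of codimension at least four, such a space is an Einstein manifold \cite{A90,CC97,CN15}, and hence is real analytic.

It is natural to ask whether the whole space has a real analytic structure. This is recorded as a folklore question by Sun, Wang and Zhang \cite[Section 5]{SWZ}. Naber conjectured that the limit is always homeomorphic to a real analytic variety (\cite[Conjecture 6.4]{Naber}; see also the introduction of \cite{HO}). The answer is positive in dimension at most four, where the limit is an orbifold with isolated singularities \cite{CN15}. It is also positive for polarized K\"ahler--Einstein manifolds \cite{DS14,DS17}. In dimension five, Huang and Ozuch \cite{HO} confirmed the conjecture away from the points that do not lie in the interior of any geodesic.

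We show that the answer is negative in general, even for a purely local and topological notion of analytic structure. A \emph{real analytic set} is the common zero locus of finitely many real analytic functions on an open subset of some $\R^N$. We call a space $X$ \emph{real analytic at $x$} if some open neighborhood of $x$ is homeomorphic to a real analytic set. We say that closed manifolds \emph{converge without collapsing} if they converge in the Gromov--Hausdorff sense to a compact space and their volumes are bounded from below.

\begin{theorem}\label{main}
For every $n\geq5$ there is a closed $n$-manifold with a sequence of Ricci-flat metrics which converges without collapsing to a space $X$, such that $X$ fails to be real analytic at every point of an $(n-5)$-dimensional torus.
\end{theorem}

Thus five is the first dimension in which the conjecture fails. The manifolds in Theorem \ref{main} are not orientable, and the proof is short. The next result, which takes more work, shows that the conjecture is not restored by assuming orientability, simple connectivity or special holonomy.

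\begin{theorem}\label{G2}
There is a sequence of closed simply connected $7$-manifolds with holonomy equal to $G_2$ which converges without collapsing to a space that is not real analytic at some point.
\end{theorem}

One may try to save the conjecture by allowing inequalities, that is, by passing to subanalytic sets. We show that the resulting structure cannot be compatible with the metric, even in the polarized K\"ahler case.

A \emph{subanalytic metric space} is a bounded globally subanalytic set $A\subset\R^N$ with a globally subanalytic distance function inducing its topology. The Euclidean distance is an example. The inner distance of a compact connected subanalytic set is bi-Lipschitz to an example \cite{KO}. A homeomorphism $h$ of metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[
d(x,x')\leq t\,d(x,x'')\quad\Longrightarrow\quad d(hx,hx')\leq\eta(t)\,d(hx,hx'').
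\]
Every bi-Lipschitz homeomorphism is quasisymmetric.

\begin{theorem}\label{metric}
There is a sequence of smooth polarized Calabi--Yau threefolds which converges without collapsing to a space $Y$ with one singular point $p$, such that the following holds. For every $k\geq0$, no open neighborhood of $(p,0)$ in $Y\times\R^k$ is quasisymmetrically homeomorphic to an open subset of a subanalytic metric space.
\end{theorem}

These theorems have two consequences. The first is that both failures can occur at one point.

\begin{corollary}\label{both}
The limit in Theorem \ref{G2} can be chosen to contain a point at which it is not real analytic, and which has no neighborhood quasisymmetrically homeomorphic to an open subset of a subanalytic metric space.
\end{corollary}

The second concerns tangent cones at infinity, which in the K\"ahler case are affine varieties \cite{DS17,LS}.

\begin{corollary}\label{cone}
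For every $n\geq5$ there is a complete Ricci-flat $n$-manifold with Euclidean volume growth whose tangent cone at infinity is not real analytic at its vertex.
\end{corollary}

The obstruction behind Theorems \ref{main} and \ref{G2} is Sullivan's theorem that links in a real analytic set have even Euler characteristic \cite{Sullivan}. We violate it by folding a line of singular points into a half-line. The folding involution must have no nearby fixed points on the approximating manifolds. We therefore use an antiholomorphic involution with an isolated fixed point, which disappears when the singularity is smoothed or resolved. For Theorem \ref{G2} the involution must also have fixed points elsewhere, in order to kill the fundamental group. We resolve these by the theorem of Joyce and Karigiannis \cite{JK}, which requires a nowhere vanishing harmonic $1$-form on the fixed locus. We produce such a form by working near a degenerate threefold on which it is parallel.

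Theorem \ref{metric} rests on a different obstruction. At distance $r$ from $p$, the smallest homologically essential $2$-cycles have diameter at least $r^{1+o(1)}$, yet this diameter is not bounded below by any multiple of $r$. In a subanalytic space this cannot happen.

Several ingredients come from earlier work. Ricci-flat quotients of K3 surfaces go back to Hitchin \cite{Hitchin}; see \cite{BB} for a recent topological application of degenerating locally hyperk\"ahler $4$-manifolds. Quotients of the product of a Calabi--Yau threefold and a circle are the basic examples in \cite{JK}. The shrinking of vanishing cycles near threefold $A_k$ singularities is known from work of Hein--Naber and Sz\'ekelyhidi \cite{Sz}, and non-polynomial convergence to tangent cones is studied in \cite{Zhang}. The invariant used for Theorem \ref{metric} is a relative of the choking horns of \cite{BFGO}.

All our examples are triangulable. We do not decide whether every non-collapsed Einstein limit space is.

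Section \ref{prelim} contains two elementary lemmas and the results that we quote. The three theorems are proved in Section \ref{proofs} and the corollaries in Section \ref{applications}. Section \ref{discussion} lists the questions that remain.

\section{Preliminaries}\label{prelim}

Homology and cohomology have rational coefficients, and $S^1=\R/\Z$. We write
\[
\chi_x(X)=\sum_j(-1)^j\dim H_j(X,X\setminus\{x\}).
\]
This depends only on the topology of $X$ near $x$. At the vertex of the cone over a compact polyhedron $K$ it equals $1-\chi(K)$.

\begin{theorem}[\cite{Sullivan}]\label{sullivan}
If $x$ is a point of a real analytic set $A$, then $\chi_x(A)$ is odd.
\end{theorem}

\begin{lemma}\label{fold}
Let $K$ be a closed manifold of odd dimension with a free smooth involution $\sigma$, and let $C(K)$ be the open cone with vertex $o$. Define $\iota(y,t)=(\sigma y,-t)$ on $C(K)\times\R$. Then for every $k\geq0$ the space
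\[
\big((C(K)\times\R)/\iota\big)\times\R^k
\]
is not real analytic at any point of $\{[o,0]\}\times\R^k$.
\end{lemma}

\begin{proof}
The space $C(K)\times\R$ is the cone over the suspension $\Sigma K$, and $\chi(\Sigma K)=2-\chi(K)=2$. The involution $\iota$ exchanges the two poles and acts freely on $\Sigma K$. Hence $\chi(\Sigma K/\iota)=1$, and the local Euler characteristic at $[o,0]$ is zero. Taking the product with $\R^k$ only shifts the degrees of the local homology. Now apply Theorem \ref{sullivan}.
\end{proof}

The next lemma turns convergence on the regular set into Gromov--Hausdorff convergence.

\begin{lemma}\label{GH}
Let $X$ be a compact connected Riemannian $n$-orbifold whose singular set has codimension at least two, and let $(U,g)$ be its regular set. Let $(M_i,g_i)$ be closed connected Ricci-flat $n$-manifolds. Suppose that $\Phi_i:U\to M_i$ are open embeddings with $\Phi_i^*g_i\to g$ in $C^0_{loc}$. Then $M_i$ converges without collapsing to $X$.
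\end{lemma}

\begin{proof}
Clearly $\liminf\vol(M_i)\geq\vol(X)$. The distance of $X$ restricts to the length distance of $U$, so uniformly for $a,b$ in compact subsets of $U$,
\begin{equation}\label{upper}
d_i(\Phi_ia,\Phi_ib)\leq d_X(a,b)+o(1).
\end{equation}
Fix $x_0\in U$, put $R=\mathrm{diam}\,X+1$, and let $B_i=B_R(\Phi_ix_0)$. Given a small $\epsilon>0$, choose a compact set $K\subset U$ which contains $x_0$ and is $\epsilon$-dense in $X$. Choose $\rho<\epsilon$ so that the closed $2\rho$-neighborhood $K'$ of $K$ lies in $U$. For large $i$ and $x\in K$ we have $B_\rho(\Phi_ix)\subset\Phi_i(B_{2\rho}(x))$. By volume comparison, all $\rho$-balls centered in $B_i$ have volume at least some $c>0$ independent of $i$.

By the codimension assumption there is $\beta\in C_c^\infty(U)$ with $\beta=1$ on $K'$ and $\int|\nabla\beta|$ as small as we like. Extend $\beta_i=\beta\circ\Phi_i^{-1}$ by zero. Suppose that this integral is small in terms of $c$ and $R$, and that $i$ is large. Then the segment inequality \cite[Theorem 2.11]{CC96} gives, for any $x\in K$ and $y\in B_i$, a minimizing geodesic from a point of $B_\rho(\Phi_ix)$ to a point of $B_\rho(y)$ along which $\int|\nabla\beta_i|<1$. This geodesic starts where $\beta_i=1$, so it stays in $\Phi_i(\mathrm{supp}\,\beta)$.

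Together with \eqref{upper}, this shows that $\Phi_i(K)$ is $3\epsilon$-dense in $B_i$. Taking $y\in\Phi_i(K)$ and pulling the geodesic back to $U$, we see that $\Phi_i|_K$ distorts distances by at most $7\epsilon$. In particular $B_i\subset B_{R-1/2}(\Phi_ix_0)$, so $B_i=M_i$ by connectedness.
\end{proof}

\begin{theorem}[{\cite[Theorem 1.1]{JK}}]\label{JK}
Let $(M,\phi,g)$ be a closed $7$-manifold with a torsion-free $G_2$-structure, and let $\iota$ be a nontrivial involution preserving $\phi$. Suppose that the fixed locus $L$ is nonempty and carries a nowhere vanishing harmonic $1$-form. Then there are a closed $7$-manifold $N$, a resolution $N\to M/\iota$ of the singular set $L$, and torsion-free $G_2$-structures on $N$ depending on a small parameter $t>0$. Their metrics converge to $g$ in $C^0$ away from the preimage of $L$ as $t\to0$. Moreover $\pi_1(N)\cong\pi_1(M/\iota)$, and the holonomy is $G_2$ if this group is finite.
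\end{theorem}

We use the following results on K\"ahler limits.

\begin{theorem}[{\cite[Theorem 1.2 and Section 4]{DS14}}]\label{DS1}
Let $(Y_i,L_i)$ be polarized manifolds of fixed dimension with trivial canonical bundles. Let $\omega_i\in2\pi c_1(L_i)$ be Ricci-flat K\"ahler metrics converging without collapsing to $Y_\infty$. After passing to a subsequence, there is an integer $m$ such that $L^2$-orthonormal bases of $H^0(Y_i,L_i^m)$ define embeddings $T_i:Y_i\to\PP^N$ with the following property. The maps $T_i$ converge to a homeomorphism from $Y_\infty$ onto the normal projective variety $\lim T_i(Y_i)$. The metric singular set corresponds to the singular set of this variety.
\end{theorem}

Let $p\in Y_\infty$. By \cite{DS17}, the tangent cone $\mathcal C$ at $p$ is unique and is an affine variety. Holomorphic functions on $\mathcal C$ expand in homogeneous ones, whose degrees form a discrete set $\mathcal D$. Put $\lambda=1/\sqrt2$. Let $\|f\|_i$ be the $L^2$ norm of $f$ on $B_{\lambda^i}(p)$ with respect to the rescaled distance $\lambda^{-i}d$, and set
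\[
\nu_i(f)=\frac{\log(\|f\|_{i+1}/\|f\|_i)}{\log\lambda}.
\]
Holomorphic functions on the rescaled balls with bounded $L^2$ norms subconverge locally uniformly to holomorphic functions on $\mathcal C$, with convergence of the norms on smaller balls \cite[Section 2.2]{DS17}.

\begin{theorem}[{\cite[Section 3]{DS17}, \cite{LX,LWX}}]\label{DS2}
In this setting the following hold.
\begin{enumerate}[(1)]
\item For each positive $\bar\nu\notin\mathcal D$ there is $i_0$ with this property: if $i\geq i_0$ and $f\neq0$ is holomorphic on $B_{\lambda^i}(p)$ with $\nu_i(f)\leq\bar\nu$, then $\nu_j(f)<\bar\nu$ for all $j>i$.
\item The limit $\nu(f)=\lim\nu_i(f)$ exists, and $\sup_{B_r(p)}|f|=r^{\nu(f)+o(1)}$ as $r\to0$.
\item Suppose that the germ at $p$ is isomorphic to the germ at the origin of
\begin{equation}\label{A3}
W=\{z_1^2+z_2^2+z_3^2+y^4=0\}\subset\C^4.
\end{equation}
Then $\nu$ is the valuation of $W$ given by the weights $(2,2,2,1)$, and
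\[
\mathcal C=\{z_1^2+z_2^2+z_3^2=0\}\cong\C\times\C^2/\{\pm1\},
\]
graded by the same weights.
\end{enumerate}
\end{theorem}

Part (3) is a special case of the algebraic description of tangent cones. The valuation $\nu$ minimizes the normalized volume \cite{LX}, and $\mathcal C$ is the K-polystable degeneration of the associated K-semistable cone \cite{LWX}. The cone $W$ is K-semistable and degenerates to the displayed flat cone \cite[Example 4.7]{LL}.

Finally we need uniform control of small loops.

\begin{lemma}[{\cite[Lemma 3.3]{SWZ}}]\label{loops}
Let $Y$ be a compact non-collapsed limit of Ricci-flat manifolds. There is $\Lambda\geq1$ such that for all $x\in Y$ and $s\leq\Lambda^{-1}$ the map $\pi_1(B_s(x))\to\pi_1(B_{\Lambda s}(x))$ has finite image. In particular every rational $1$-cycle in $B_s(x)$ bounds in $B_{\Lambda s}(x)$.
\end{lemma}

\section{Proof of the main theorems}\label{proofs}

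We begin with the example that requires only the Kummer construction.

\begin{proof}[Proof of Theorem \ref{main}]
Let $T^4=\C^2/\Z[\sqrt{-1}]^2$ with its flat K\"ahler form $\omega_0$, and define
\[
\tau(z_1,z_2)=(-\bar z_2,\bar z_1).
\]
This is an antiholomorphic isometry with $\tau^2=-1$. It induces an antiholomorphic involution of $T^4/\{\pm1\}$ and of its minimal resolution $Z$.

The involution of $Z$ is free. Indeed, $\tau z=\pm z$ implies $z=\tau^2z=-z$, so a fixed point would lie on an exceptional curve. On an invariant exceptional curve $\tau$ acts by $[z_1:z_2]\mapsto[-\bar z_2:\bar z_1]$, which has no fixed point.

Let $E_1,\dots,E_{16}$ be the exceptional curves. For small $s>0$ the class $[\omega_0]-s\sum[E_j]$ contains a unique Ricci-flat K\"ahler form $\omega_s$. As $s\to0$, these forms converge to $\omega_0$ locally uniformly outside the curves \cite{Donaldson}. The form $-\tau^*\omega_s$ is a Ricci-flat K\"ahler form in the same class, so it equals $\omega_s$. Hence $\tau$ is an isometry.

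The involution $\iota(z,t)=(\tau z,-t)$ acts freely and isometrically on $Z\times S^1$. We obtain Ricci-flat metrics on the closed manifold
\[
M=\big((Z\times S^1)/\iota\big)\times T^{n-5}.
\]
By Lemma \ref{GH} they converge without collapsing to $X=(T^5/\Z_4)\times T^{n-5}$, where $\Z_4$ is generated by $(z,t)\mapsto(\tau z,-t)$. Near the origin, $T^5/\Z_4$ is $(C(\R\PP^3)\times\R)/\iota$, and $\tau$ acts freely on $\R\PP^3$. Lemma \ref{fold} completes the proof.
\end{proof}

Theorems \ref{G2} and \ref{metric} come from a single singular threefold, which we now construct.

Let $P=(\PP^1)^3$ with affine coordinates $x_1,x_2,x_3$, and let $H=\mathcal O(2,2,2)=K_P^{-1}$. For $G\in H^0(P,H^2)$ define the double cover
\[
\pi:Y_G=\{w^2=G\}\longrightarrow P
\]
inside the total space of $H$. It is polarized by $\pi^*H$. Its singular points lie exactly over those of $\{G=0\}$. The form $\Omega_G=w^{-1}dx_1\wedge dx_2\wedge dx_3$ trivializes the canonical bundle of its regular part.

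If $G$ has real coefficients, conjugation defines an antiholomorphic involution $\sigma$ of $Y_G$, with fixed locus $Y_G(\R)$. The degrees of $G$ are even, so $G$ has a well-defined sign at real points of $P$. The locus $Y_G(\R)$ lies over $\{G\geq0\}$.

Fix a real form $f(x_1,x_2)$ of bidegree $(4,4)$ such that
\begin{enumerate}[(a)]
\item $f$ has a nondegenerate local maximum, with value $0$, at the origin of $\R^2$;
\item $f$ is positive at some real point;
\item the complex curve $\{f=0\}\subset\PP^1\times\PP^1$ is smooth away from the origin.
\end{enumerate}
Conditions (a) and (b) hold for $x_1^4-x_1^2-x_2^2$, and they are open among real forms singular at the origin. That linear system has no other base point, so Bertini's theorem lets us arrange (c). Choose a closed disc $D\subset\R^2$ about the origin with $f<0$ on $D\setminus\{0\}$. Put
\[
T=D\times\R\PP^1,\qquad F_\infty=f\cdot(1+x_3^4).
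\]

\begin{lemma}\label{forms}
Every neighborhood of $F_\infty$ contains a real form $F$ with the following properties.
\begin{enumerate}[(1)]
\item $Y_F$ has exactly one singular point $p$. Near $p$ it is isomorphic to \eqref{A3}, with $\sigma$ acting by conjugation of the coordinates.
\item $F$ is a limit of real forms $F_i$ such that $Y_{F_i}$ is smooth and $F_i<0$ on $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subtract from $f$ a small multiple of $(1+x_1^2)^2(1+x_2^2)^2$, and then perturb generically. This gives a real form $f'$, as close to $f$ as we like, which is negative on $D$. Its zero curve is smooth and meets $\{f=0\}$ transversally at smooth points. Write $x_3=b/a$ and set
\[
F=a^4f+b^4f'.
\]
A singular point of $\{F=0\}$ satisfies
\[
a^3f=0,\qquad b^3f'=0,\qquad a^4df+b^4df'=0.
\]
The case $a=0$ is excluded by the smoothness of $\{f'=0\}$, and the case $ab\neq0$ by transversality. If $b=0$, the only solution is the node of $\{f=0\}$. So the only singular point $p$ of $Y_F$ lies over the origin.

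Near the origin $F=f'\cdot(f/f'+x_3^4)$, where $f'(0)<0$ and $f/f'$ has positive definite Hessian. The real analytic Morse lemma gives holomorphic coordinates $z_1,z_2$, compatible with conjugation, in which $f/f'=z_1^2+z_2^2$. Taking $z_3=w/\sqrt{-f'}$ and $y=x_3$ proves (1).

Let $Q=\prod_j(1+x_j^2)^2$. Since $F\leq0$ on $T$, we have $F-\delta Q<0$ on $T$ for $\delta>0$. The origin is an isolated critical point of $F/Q$, with critical value zero, and $\{F=0\}$ is smooth elsewhere. Hence $\{F-\delta Q=0\}$ is smooth for all small $\delta>0$. This proves (2).
\end{proof}

Give $H$ its standard $SU(2)^3$-invariant metric, with curvature form $\omega_P$. For smooth $Y_G$, let $\omega_G\in2\pi c_1(\pi^*H)$ be Yau's Ricci-flat metric. We need continuity of these metrics in a family with many parameters. The proof follows standard lines; compare \cite{RZ}.

\begin{lemma}\label{continuity}
There is a neighborhood $\mathcal U$ of $F_\infty$ such that for every $G\in\mathcal U$ the equation
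\begin{equation}\label{MA}
(\omega_P+\ddb\varphi_G)^3=c_G|G|^{-1}\omega_P^3,\qquad\sup\varphi_G=0,
\end{equation}
with $c_G$ the normalizing constant, has a unique continuous $\omega_P$-plurisubharmonic solution. The maps $G\mapsto\varphi_G\in C^0(P)$ and $G\mapsto|G|^{-1}\in L^{3/2}(P)$ are continuous.

Moreover, suppose that $G_i\to G$ in $\mathcal U$ and that each $Y_{G_i}$ is smooth. Then $\omega_{G_i}$ converges to the K\"ahler form $\pi^*(\omega_P+\ddb\varphi_G)$, smoothly on compact subsets of the regular part of $Y_G$.
\end{lemma}

\begin{proof}
The divisor $\{F_\infty=0\}$ is reduced with normal crossings, so $|F_\infty|^{-1}\in L^q$ for all $q<2$. By the semicontinuity theorem of Demailly and Koll\'ar \cite[Theorem 0.2]{DK}, the map $G\mapsto|G|^{-1}\in L^{3/2}$ is defined and continuous on a neighborhood $\mathcal U$ of $F_\infty$. The assertions about $\varphi_G$ follow from Ko\l odziej's existence, uniqueness and stability theorems \cite{Ko98,Ko03}.

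Up to a constant, $\pi^*(|G|^{-1}\omega_P^3)$ is the volume form of $\Omega_G$. If $Y_G$ is smooth, then $\omega_G$ is invariant under the covering involution. Its potential therefore descends to a solution of \eqref{MA}, and $\omega_G=\pi^*(\omega_P+\ddb\varphi_G)$.

The total space of $H$ embeds in $\PP^{27}$ by $w$ and the sections of $H$. The induced Fubini--Study form is $\theta=\pi^*\omega_P+\ddb\log(1+|w|^2)$. Thus $\omega_i:=\omega_{G_i}=\theta+\ddb\psi_i$ with $\psi_i$ uniformly bounded. The Chern--Lu inequality gives a constant $A$, independent of $i$, such that
\[
\Delta_{\omega_i}\big(\log\tr_{\omega_i}\theta-A\psi_i\big)\geq\tr_{\omega_i}\theta-3A.
\]
The maximum principle yields $\theta\leq C\omega_i$.

Near a regular point of $Y_G$, the implicit function theorem gives converging holomorphic charts on $Y_{G_i}$. In these charts the volume forms $\omega_i^3$ converge smoothly to a positive form. Hence $\omega_i\leq C'\theta$ there. The Evans--Krylov and Schauder estimates bound all derivatives, and the uniform convergence of the potentials identifies the limit.
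\end{proof}

\begin{lemma}\label{harmonic}
There is a neighborhood $\mathcal U'\subset\mathcal U$ of $F_\infty$ with the following property. If $G\in\mathcal U'$ is real, $Y_G$ is smooth and $G<0$ on $T$, then $Y_G(\R)$ is nonempty and carries a nowhere vanishing $1$-form that is harmonic for the metric induced by $\omega_G$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the part of the real locus of $\{u^2=f\}$ lying over the complement of $D$. By (b) and (c) it is a nonempty closed smooth surface. The form $1+x_3^4$ has a holomorphic square root near $\R\PP^1$, real on $\R\PP^1$. The substitution $w=u\sqrt{1+x_3^4}$ identifies $Y_{F_\infty}$, for $x_3$ near $\R\PP^1$, with the product of $\{u^2=f\}$ and an annulus. The part of $Y_{F_\infty}(\R)$ outside $\pi^{-1}(T)$ becomes
\[
L_\infty=\Sigma\times\R\PP^1,
\]
and it lies in the regular part.

For $G=F_\infty$, both $\omega_P$ and the density in \eqref{MA} are products. By uniqueness, $\varphi_{F_\infty}$ is the sum of a function of $(x_1,x_2)$ and a function of $x_3$. So the metric induced on $L_\infty$ is a product, and the unit $1$-form $\alpha$ along the circle factor is parallel.

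Let $G_i\to F_\infty$ be real forms with $Y_{G_i}$ smooth and $G_i<0$ on $T$. There are no real points of $Y_{G_i}$ over $T$. Outside $T$ the real equation $w^2=F_\infty$ cuts out $L_\infty$ transversally, and $F_\infty<0$ on $\partial T$. Hence $Y_{G_i}(\R)$ converges smoothly to $L_\infty$. By Lemma \ref{continuity} the induced metrics converge smoothly as well. The harmonic representatives of $[\alpha]$ then converge uniformly to $\alpha$, so they have no zeros for large $i$. Since the sequence was arbitrary, the lemma follows.
\end{proof}

From now on we fix $F,F_i\in\mathcal U'$ as in Lemma \ref{forms}. We write $Y=Y_F$ and $Y_i=Y_{F_i}$, and we let $d_i$ be the distance of $\omega_i=\omega_{F_i}$.

\begin{lemma}\label{limit}
After passing to a subsequence, $(Y_i,d_i)$ converges without collapsing to $(Y,d)$, where $d$ is a distance inducing the usual topology of $Y$. Moreover $d_i(q_i,q_i')\to d(q,q')$ whenever $q_i\to q$ and $q_i'\to q'$ in the total space of $H$.
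\end{lemma}

\begin{proof}
The volume of $Y_i$ is independent of $i$. By Lemma \ref{continuity} there are points $o_i\in Y_i$ with $\vol\,B_1(o_i)\geq c>0$. If some point is at distance $R\geq2$ from $o_i$, volume comparison for annuli around that point gives $c\leq CR^{-1}\vol(Y_i)$. So the diameters are bounded, and Theorem \ref{DS1} applies to a subsequence.

For every $m\geq1$ we have
\[
H^0(Y_i,\pi^*H^m)=H^0(P,H^m)\oplus w\,H^0(P,H^{m-1}).
\]
This vector space is independent of $i$, and it also embeds $Y$. By Lemma \ref{continuity}, the $L^2$ inner products on it converge to a positive definite one. The embeddings $T_i$ therefore differ from the restrictions of one fixed embedding by projective transformations that subconverge. Hence $\lim T_i(Y_i)$ is a projective image of $Y$, and both assertions follow from Theorem \ref{DS1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{G2}]
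The uniqueness of the Ricci-flat metric gives $\sigma^*\omega_i=-\omega_i$. Also $\sigma^*\Omega_{F_i}=\overline{\Omega}_{F_i}$. For a suitable constant $c_i>0$, the form
\[
\phi_i=dt\wedge\omega_i+c_i\,\mathrm{Re}\,\Omega_{F_i}
\]
is a torsion-free $G_2$-structure inducing the product metric on $Y_i\times S^1$. It is preserved by $\iota(q,t)=(\sigma q,-t)$. The fixed locus is $Y_i(\R)\times\{0,\frac12\}$. By Lemma \ref{harmonic} it is nonempty and carries a nowhere vanishing harmonic $1$-form.

We claim that $X_i=(Y_i\times S^1)/\iota$ is simply connected. The divisor $\{w=0\}$ is smooth and ample in $Y_i$, and it maps isomorphically onto an ample divisor of $P$. Applying the Lefschetz theorem twice gives $\pi_1(Y_i)\cong\pi_1(P)=1$. A loop in $Y_i/\sigma$ based at the image of a fixed point lifts to a loop, so $Y_i/\sigma$ is simply connected too. The space $X_i$ is $Y_i\times[0,\frac12]$ with each end divided by $\sigma$. The claim follows from van Kampen's theorem.

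By Theorem \ref{JK} and Lemma \ref{GH}, there is a closed simply connected manifold $N_i$ with holonomy $G_2$ such that
\[
d_{GH}(N_i,X_i)<1/i,\qquad\vol(N_i)\geq\tfrac12\vol(X_i).
\]
The involution $\sigma$ is defined on the total space of $H$. So Lemma \ref{limit} shows that it is an isometry of $(Y,d)$, and that $X_i$ converges to
\begin{equation}\label{X}
X=(Y\times S^1)/\iota.
\end{equation}
Thus $N_i$ converges to $X$ without collapsing.

On $W$ consider the function $\varrho=(|z|^2+|y|^4)^{1/4}$. The weighted dilations $(z,y)\mapsto(s^2z,sy)$ identify $W$ with the cone over the closed $5$-manifold $K=\{\varrho=1\}$, and they commute with $\sigma$. The only real point of $W$ is the origin, so $\sigma$ acts freely on $K$. By Lemma \ref{fold}, $X$ is not real analytic at $[p,0]$.
\end{proof}

We turn to the metric geometry of $Y$ near $p$. Let $O$ be a metric space, $S\subset O$ a closed set, and $\xi\in H^2(O\setminus S)$. For $x\notin S$ put
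\begin{equation}\label{mu}
r(x)=d(x,S),\qquad\mu(x)=\inf\big\{t\in(0,1):\ \xi|_{B_{t\,r(x)}(x)}\neq0\big\},
\end{equation}
with the convention $\inf\emptyset=1$. Thus $\mu$ is the relative size of the smallest ball around $x$ on which $\xi$ is visible.

We first take $O$ to be the neighborhood $U=\{\varrho<\epsilon_0\}$ of $p$ in $Y$, with $S=\{p\}$. The monodromy of \eqref{A3} has eigenvalues $1$ and $\pm\sqrt{-1}$, each of multiplicity one \cite[Theorem 9.1]{Milnor}. By the Wang sequence, $H^2(U\setminus\{p\})\cong H^2(K)\cong\Q$. Let $\xi$ be a generator.

\begin{proposition}\label{cycles}
The function $\mu$ on $U\setminus\{p\}$ has the following properties.
\begin{enumerate}[(1)]
\item $\liminf_{q\to p}\mu(q)=0$.
\item For every $\epsilon>0$ we have $\mu(q)\geq r(q)^\epsilon$ for all $q$ sufficiently close to $p$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (1)]
The idea is that the link of $\mathcal C$ is $S^5/\{\pm1\}$, which has no second rational homology. So $\xi$ must be carried by cycles that disappear in the tangent cone.

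Suppose that $\mu\geq c_0>0$ near $p$. We rescale the distance by $\lambda^{-j}$ with $j$ large, and write $A_j(a,b)$ for the closed annulus about $p$ with radii $a,b$ in the rescaled metric. Then $\xi$ vanishes on every ball of radius $c_0/4$ centered in $A_j(\frac13,3)$. Fix a singular cocycle representing $\xi$, and choose $\delta>0$ with $3\Lambda\delta<c_0/4$, where $\Lambda$ is given by Lemma \ref{loops}.

A generator of $H_2(U\setminus\{p\})$ can be represented on any level set $\{\varrho=s\}$ with $s<\epsilon_0$. So it is represented both in $B_2(p)\setminus\{p\}$ and in $U\setminus\overline{B_1(p)}$. By the Mayer--Vietoris sequence there is a singular $2$-cycle $\zeta_j$ in $A_j(1,2)$ with $\xi(\zeta_j)\neq0$. We shall show that $\xi(\zeta_j)=0$ for large $j$.

For a metric space $E$, let $V_s(E)$ be the rational chain complex generated by ordered tuples of points of diameter less than $s$. If the simplices of a singular chain $\zeta$ have diameter less than $s$, let $\hat\zeta\in V_s(E)$ be the chain of their vertices.

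{\bf Step 1.} \emph{There is a $2$-cocycle $\psi$ on $V_\delta(A_j(\frac13,3))$ such that $\psi(\hat\zeta)=\xi(\zeta)$ for every singular $2$-cycle $\zeta$ in this annulus whose simplices have diameter less than $\delta$.}

Define a chain map $\Psi$ to singular chains in degrees at most two. Send a point to itself and a pair to a minimizing geodesic. For a triple $(x_0,x_1,x_2)$, the $1$-cycle $\Psi\partial(x_0,x_1,x_2)$ lies in $B_{2\delta}(x_0)$. By Lemma \ref{loops} it bounds a chain in $B_{2\Lambda\delta}(x_0)$, which we take as the image of the triple. Put $\psi=\xi\circ\Psi$. The image under $\Psi$ of the boundary of a quadruple is a $2$-cycle in $B_{3\Lambda\delta}(x_0)$, where $\xi$ vanishes. So $\psi$ is a cocycle.

For each singular edge $e$ of diameter less than $\delta$, choose a $2$-chain $\Theta e$ in $B_{\Lambda\delta}(e(0))$ with boundary $\Psi\hat e-e$. For each simplex $s$ of $\zeta$, the chain $\Psi\hat s-s-\Theta\partial s$ is a cycle in a ball of radius $3\Lambda\delta$. So $\xi$ vanishes on it. Summing over $s$ and using $\partial\zeta=0$ gives $\psi(\hat\zeta)=\xi(\zeta)$.

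{\bf Step 2.} \emph{Let $E\subset\mathcal C$ be the closed annulus with radii $\frac12,\frac52$. There is $\delta'\in(0,\delta/2)$ such that every $2$-cycle of $V_{\delta'}(E)$ bounds in $V_{\delta/2}(E)$.}

By Theorem \ref{DS2}, $E$ is homeomorphic to the product of $S^5/\{\pm1\}$ with an interval. So it is uniformly locally contractible and $H_2(E)=0$. If $\delta'$ is small, we can fill in edges and then triangles. This writes any $2$-cycle of $V_{\delta'}(E)$ as $\hat\zeta$, where $\zeta$ is a singular cycle whose simplices have diameter less than $\delta/2$. Write $\zeta=\partial b$ and subdivide $b$ until its simplices are equally small. The chain homotopy between $\zeta$ and its subdivision stays in the images of the simplices of $\zeta$. Taking vertices proves the assertion.

{\bf Step 3.} Subdivide $\zeta_j$ so that its simplices have diameter less than $\delta'/2$. The pointed convergence to $\mathcal C$ provides maps
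\[
\alpha_j:A_j(1,2)\to E,\qquad\beta_j:E\to A_j(\tfrac13,3)
\]
whose distortions tend to zero and whose composition tends uniformly to the identity. For large $j$, Step 2 shows that $\alpha_j\hat\zeta_j$ bounds in $V_{\delta/2}(E)$. Hence $\beta_j\alpha_j\hat\zeta_j$ bounds in $V_\delta(A_j(\frac13,3))$. In this complex it is homologous to $\hat\zeta_j$, by the prism operator. Step 1 now gives $\xi(\zeta_j)=\psi(\hat\zeta_j)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of (2)]
We first show that
\begin{equation}\label{lower}
\varrho(q)\geq r(q)^{1+o(1)}\qquad\text{as }q\to p.
\end{equation}
Let $\mathcal V$ be the span of $z_1,z_2,z_3,y^2$, with a fixed norm $|\cdot|$. By Theorem \ref{DS2}(3), every nonzero $g\in\mathcal V$ has $\nu(g)=2$.

We claim that $\nu_i(g)\to2$ uniformly in $g\neq0$. Let $\bar\nu\notin\mathcal D$ and let $i_0$ be as in Theorem \ref{DS2}(1). If $\bar\nu<2$, then $\nu_i(g)>\bar\nu$ for all $i\geq i_0$, since otherwise $\nu(g)\leq\bar\nu$. If $\bar\nu>2$, the open sets $\{\nu_i<\bar\nu\}$, $i\geq i_0$, increase with $i$ and cover the compact space $\PP(\mathcal V)$. So one of them is all of $\PP(\mathcal V)$. This proves the claim. It follows that, uniformly in $g$,
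\begin{equation}\label{norms}
\|g\|_i=\lambda^{2i+o(i)}|g|.
\end{equation}

By the claim, $\|\cdot\|_i$-orthonormal bases of $\mathcal V$ are bounded on every fixed ball of the rescaled metric. They subconverge to four orthonormal holomorphic functions on $\mathcal C$. The rescaled norms of these functions on consecutive balls have ratio exactly $\lambda^2$, so they are homogeneous of degree two. The space of such functions on $\mathcal C$ has dimension four, and its only common zero is the vertex.

By compactness we obtain $c>0$ with the following property. If $i$ is large and $\lambda^{i+1}<r(q)\leq\lambda^i$, there is $g\in\mathcal V$ with $\|g\|_i=1$ and $|g(q)|\geq c$. On the other hand $|g(q)|\leq C|g|\,\varrho(q)^2$. Together with \eqref{norms} this gives \eqref{lower}.

Now write $r=r(q)$. By Theorem \ref{DS2}, on $B_{2r}(p)$ we have $|z|\leq r^{2+o(1)}$ and $|y|\leq r^{1+o(1)}$. The ball $B_{r/2}(q)$ is smooth and Ricci-flat, and the coordinates are harmonic. By the Cheng--Yau gradient estimate, on the ball $B=B_{r^{1+\epsilon}}(q)$ we have
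\[
|z-z(q)|\leq r^{2+\epsilon+o(1)},\qquad|y-y(q)|\leq r^{1+\epsilon+o(1)}.
\]
Apply the weighted dilation that moves $q$ to $K=\{\varrho=1\}$. By \eqref{lower}, the image of $B$ has Euclidean diameter at most $r^{\epsilon+o(1)}$, which tends to zero. Since $K$ is compact and lies in the smooth part of $W$, this image is contained in a contractible subset of $\{\frac12<\varrho<2\}$ once $r$ is small. Dilating back, $B$ lies in a contractible subset of $U\setminus\{p\}$. Hence $\xi|_B=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{metric}]
We use the sequence in Lemma \ref{limit}. Suppose that $h:O\to A$ is a quasisymmetric homeomorphism from an open neighborhood $O$ of $o=(p,0)$ in $Y\times\R^k$ onto an open subset of a subanalytic metric space. Replace $A$ by the component of $h(o)$ in its intersection with a small Euclidean ball. We may then assume that $A$ is connected and globally subanalytic, and that $O$ is a bounded subset of $U\times\R^k$.

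Let $S=O\cap(\{p\}\times\R^k)$, and pull $\xi$ back to $O\setminus S$. Define $r,\mu$ on $O\setminus S$ by \eqref{mu}. A ball in the product projects onto a ball in $Y$ and contains a copy of that ball. Hence for $x=(q,u)$ near $o$ we have $r(x)=r(q)$ and $\mu(x)=\mu(q)$. Define $\tilde r,\tilde\mu$ on $A\setminus h(S)$ in the same way, using the class that corresponds to $\xi$.

We claim that $\tilde r$ and $\tilde\mu$ are subanalytic; see \cite{vdD,vdDM} for the standard facts used here. Since $H_2(K)\neq0$, the set $h(S)$ consists exactly of the points where the local homology of $A$ is not that of a $(6+k)$-manifold. So it is a union of open simplices of a subanalytic triangulation. Thus $h(S)$ and $\tilde r$ are subanalytic.

Next consider the family of pairs
\[
\big(A\setminus h(S),\ B_{t\,\tilde r(a)}(a)\big),\qquad a\in A\setminus h(S),\quad0<t<1.
\]
By Hardt's triviality theorem, the parameter space is a finite union of connected subanalytic sets over each of which this family is topologically trivial. The balls belonging to one piece are related by isotopies of $A\setminus h(S)$. So the restriction of $\xi$ vanishes either on all of them or on none. The claim follows.

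The spaces $O$ and $A$ are bounded and connected. Hence $h$ and $h^{-1}$ are H\"older continuous, and both are quasisymmetric with $\eta(t)=C\max(t^\gamma,t^{1/\gamma})$ for some $\gamma\in(0,1]$ \cite[Chapters 10 and 11]{Heinonen}. If $d(x,x')<t\,r(x)$, then $d(x,x')\leq t\,d(x,x'')$ for every $x''\in S$. Taking the infimum over $x''$ gives $d(hx,hx')\leq\eta(t)\,\tilde r(hx)$. The same argument applies to $h^{-1}$. After adjusting $C$ and $\gamma$ we obtain
\begin{equation}\label{transfer}
\tilde\mu(hx)\leq C\mu(x)^\gamma,\qquad\mu(x)\leq C\tilde\mu(hx)^\gamma,\qquad\tilde r(hx)\leq Cr(x)^\gamma.
\end{equation}

By Proposition \ref{cycles}(1) and \eqref{transfer}, the point $(h(o),0)$ lies in the closure of the graph of $\tilde\mu$. The curve selection lemma gives a subanalytic curve $a(s)$ in $A\setminus h(S)$ with $a(s)\to h(o)$ and $\tilde\mu(a(s))\to0$ as $s\to0$. Subanalytic functions of one variable have Puiseux expansions. So there is $\kappa>0$ such that $\tilde\mu(a(s))\leq\tilde r(a(s))^\kappa$ for small $s$. For $x(s)=h^{-1}(a(s))$, the inequalities \eqref{transfer} give
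\[
\mu(x(s))\leq C'\,r(x(s))^{\kappa\gamma^2}.
\]
This contradicts Proposition \ref{cycles}(2) with $\epsilon=\kappa\gamma^2/2$.
\end{proof}

\begin{remark}
The last proof uses only triangulation, Hardt triviality, curve selection and polynomial growth of functions of one variable. So Theorem \ref{metric} also holds for metric spaces definable in any polynomially bounded o-minimal expansion of the real field.
\end{remark}

\section{Applications}\label{applications}

\begin{proof}[Proof of Corollary \ref{both}]
Let $X$ be the space \eqref{X}. We have seen that it is not real analytic at $[p,0]$. Every neighborhood of this point contains points $[p,t]$ with $0<t<\frac12$. Near such a point, $X$ is isometric to a neighborhood of $(p,0)$ in $Y\times\R$. A restriction of a quasisymmetric map is quasisymmetric, so Theorem \ref{metric} with $k=1$ applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cone}]
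Let $E$ be the Eguchi--Hanson space, viewed as the minimal resolution of $\C^2/\{\pm1\}$. Its K\"ahler potential outside the exceptional curve depends only on $|z|$. So the antiholomorphic map $\tau$ from the proof of Theorem \ref{main} induces an isometric involution of $E$, and as before it is free. With $\iota(z,t)=(\tau z,-t)$, the manifold
\[
\big((E\times\R)/\iota\big)\times\R^{n-5}
\]
is complete and Ricci-flat, and has Euclidean volume growth. Its tangent cone at infinity is $(\R^5/\Z_4)\times\R^{n-5}$, to which Lemma \ref{fold} applies.
\end{proof}

\begin{remark}
For a finite group $\Gamma\subset O(n)$, the rational local homology of $\R^n/\Gamma$ at the origin is $\Q$ in degree $n$ if $\Gamma\subset SO(n)$, and is zero otherwise. So Sullivan's obstruction never appears on an orientable orbifold. This is why Theorem \ref{G2} requires a singularity that is not a quotient singularity.
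\end{remark}

\section{Discussion}\label{discussion}

Our theorems show that the conjectural structure of Einstein limit spaces has to be reformulated. The examples are homeomorphic to semialgebraic sets, so the following version of the question remains open.

\begin{question}
Is every non-collapsed Einstein limit space triangulable? Is it locally bi-H\"older homeomorphic to a subanalytic set?
\end{question}

At the points where our examples fail to be real analytic, they are finite quotients of the real analytic sets $\R^n$ or $W\times\R$. The finite group is the local fundamental group of the regular set, in the sense of \cite[Section 5]{SWZ}. This suggests a second reformulation.

\begin{question}
Is a non-collapsed Einstein limit space locally homeomorphic to the quotient of a real analytic set by a finite group? Is the local Euler characteristic odd at every point where the local fundamental group of the regular set is trivial?
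\end{question}

Finally, the five-dimensional example of Theorem \ref{main} is not orientable. We do not know whether a non-collapsed limit of orientable Einstein $5$-manifolds can fail to be real analytic.

\end{document}
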